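\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\eps{\varepsilon}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\tr{\operatorname{tr}}

\title[Floquet instability of Stokes layers]{Floquet instability of Stokes layers and
the threshold of wall driven instability for Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Couette flow can be made exponentially unstable by a tangential vibration
of one wall of size $C\nu^{1/2}$, and that no vibration of size $c\nu^{1/2}$ does so.
There is no body force and no numerical input. The instability comes from the Stokes layer.
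We show that every nonconstant analytic periodic wall motion, including the classical
sinusoid, is exponentially close, at large Reynolds number, to one whose Stokes layer has a
growing Floquet mode, with the growth rate predicted by the frozen Rayleigh equation.
In particular a generic smooth Stokes layer is unstable at arbitrarily large Reynolds numbers.
The instability also occurs in pulsating pipe flow.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the unforced Navier-Stokes equations
\beq\label{NS}
\partial_t u+(u\cdot\nabla)u-\nu\Delta u+\nabla p=0,\qquad \nabla\cdot u=0
\eeq
in the strip $\mathbb T\times(-1,1)$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with
\beq\label{BC}
u(t,x,-1)=(-1+g(t),0),\qquad u(t,x,1)=(1,0).
\eeq
The vibration $g$ of the lower wall is smooth and periodic in time. Let $W(t,y)$ be the
periodic solution of $\partial_tW=\nu\partial_y^2W$ with $W(t,-1)=g(t)$ and $W(t,1)=0$. Then
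$$
U_g=(y+W(t,y),0)
$$
solves \eqref{NS}, \eqref{BC}. For $g=0$ it is the Couette flow, which is linearly stable for
every $\nu$ \cite{Rom}. The eigenvalues of the period map of the equations linearized at $U_g$
are called Floquet multipliers.

Bian, Grenier, Masmoudi and Zhao \cite{BGMZ} proposed that the boundary layer destabilizes
Couette flow as soon as its amplitude exceeds $\nu^{1/2}$. The layer they construct is driven by
a time periodic slip velocity. They observe numerically that its profile at one instant is unstable
for the Rayleigh equation, and deduce a short burst of growth under a small external force.
An unstable instantaneous profile does not make a time dependent flow unstable. Our first result
shows that $\nu^{1/2}$ is the threshold for a true exponential instability driven by the boundary.

\begin{theorem}\label{thmC}
There exist $\nu_0,c_0,c_1,C_1>0$ and a real trigonometric polynomial $\Phi$ with mean zero
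such that the following holds for $0<\nu\le\nu_0$.
\begin{enumerate}
\item[(i)] If $\|g\|_{L^\infty}\le c_0\nu^{1/2}$, whatever the period of $g$, all the Floquet
multipliers of $U_g$ lie in the open unit disc.
\item[(ii)] Let $\eps\ge C_1\nu^{1/2}$ and $g(t)=\eps\Phi(\eps^2t/\nu)$. For at least
$c_1\eps/\nu$ wave numbers, the linearized equations have a Floquet solution with exponential
growth rate at least $c_1\eps^2/\nu$. Moreover, for every $s$, there are smooth initial data
arbitrarily close to $U_g(0)$ in $H^s$ whose solutions of \eqref{NS}, \eqref{BC} satisfy
$$
\sup_{t\ge0}\|u(t)-U_g(t)\|_{L^\infty}\ge c_1\eps .
$$
\end{enumerate}
\end{theorem}

For $\eps=C_1\nu^{1/2}$, the function $g$ is $\nu^{1/2}$ times a fixed trigonometric polynomial.
The threshold is therefore $\nu^{1/2}$, up to constants, in every norm $C^k$.
Part (ii) also holds for pipe flow, see Theorem \ref{thmP}.

Part (ii) is a consequence of a theorem on the flow above an oscillating plate. Let $\phi$ be real,
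smooth and $2\pi$-periodic. Its \emph{Stokes layer} is
\beq\label{w}
w(t,Y)=\sum_{k\in\mathbb Z}\hat\phi_k\,e^{ikt-\sqrt{ik}\,Y},\qquad Y>0,
\eeq
where the square root has nonnegative real part. This is the bounded periodic solution of the heat
equation with $w(t,0)=\phi(t)$. At Reynolds number $R$, a perturbation with stream function
$e^{i\alpha X}\psi(t,Y)$ obeys
\beq\label{OS}
\partial_t\Delta_\alpha\psi+i\alpha R\,(w\Delta_\alpha\psi-w''\psi)=\Delta_\alpha^2\psi,
\qquad \psi(t,0)=\psi'(t,0)=0,
\eeq
where primes denote $\partial_Y$ and $\Delta_\alpha=\partial_Y^2-\alpha^2$.
Let $\rho(\phi,\alpha,R)$ be the spectral radius of the period map of \eqref{OS} in the energy space.
If $\rho>1$, there is a Floquet multiplier of modulus $\rho$.

For a profile $V(Y)$, let $\gamma(V)$ be the largest value of $\alpha\,\Im c$ among the nonzero
solutions of the Rayleigh equation
\beq\label{Ray}
(V-c)\Delta_\alpha\psi=V''\psi,\qquad \psi\in H^1_0(0,\infty),\qquad \Im c>0,
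\eeq
and let $\gamma(V)=0$ if there is none. Freezing time in \eqref{OS} suggests a growth
$e^{R\Gamma}$ per period, where
$$
\Gamma(\phi,\alpha)=\int_0^{2\pi}\gamma(w(t,\cdot))\,dt .
$$

\begin{theorem}\label{thmS}
Let $\phi$ be real analytic, $2\pi$-periodic and not constant.
\begin{enumerate}
\item[(i)] For every small enough $\alpha>0$,
\beq\label{H}
\gamma(w(t,\cdot))>0\quad\hbox{for all }t .
\eeq
\item[(ii)] Let $\alpha>0$ satisfy \eqref{H}, let $k\ge2$ and $\eta>0$. There is $c>0$ such that, for
every large enough $R$, there is a smooth $2\pi$-periodic function $\phi_R$ with
$$
\|\phi_R-\phi\|_{C^k}\le e^{-cR},\qquad
\Bigl|\frac1R\log\rho(\phi_R,\alpha,R)-\Gamma(\phi,\alpha)\Bigr|\le\eta .
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corG}
For every $\phi$ in a residual subset of $C^\infty(\mathbb T)$, there is $\alpha>0$ such that
$$
\limsup_{R\to\infty}\frac1R\log\rho(\phi,\alpha,R)=\Gamma(\phi,\alpha)>0 .
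$$
\end{corollary}

Theorem \ref{thmS} (i) also yields a proof of the claim which is checked numerically in \cite{BGMZ},
see Corollary \ref{corClaim}. Two limitations should be kept in mind. We do not decide whether the
exact sinusoid $\phi=\cos t$ is unstable. And Theorem \ref{thmC} measures the size of a vibration of
the wall, not the size of an initial perturbation between steady walls.

Let us describe the mechanism. The extrema of $w(t,\cdot)$ are born at the wall, travel outwards and
fade. Each one carries an unstable Rayleigh mode. A perturbation which follows one mode therefore
stops growing, unless it is handed over to a younger one. We produce this transfer with short bursts of
very fast oscillations in the wall velocity. To second order in its amplitude, a burst acts on the
perturbation as an operator of rank one: it reads the vorticity at the wall and turns it into a slip
velocity. With $n$ bursts per period, one Taylor coefficient of the period map is close to an operator
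of rank one, whose trace is a product of $n$ responses from the wall to the wall. We show that this
product is nearly $e^{R\Gamma}$. A large trace then forces a large multiplier for some real value of
the amplitudes.

The stability of the Stokes layer has been studied by formal and numerical methods since the work of
von Kerczek and Davis \cite{vKD} and Hall \cite{Hall78}, who found no growing Floquet mode. Cowley
\cite{Cow} and Hall \cite{Hall03} analysed the instantaneous Rayleigh modes and the difficulty of
continuing them over a period. Blennerhassett and Bassom \cite{BB} computed a growing mode beyond a
critical Reynolds number. Thomas, Blennerhassett, Bassom and Davies \cite{TBBD} found numerically that
a weak high frequency component in the wall velocity lowers this number considerably. To our knowledge,
Floquet instability had not been proved for any Stokes layer. The idea of reaching the integral of the
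instantaneous growth rates through small perturbations goes back to Millionshchikov \cite{Mil}, for
ordinary differential equations and arbitrary perturbations of the coefficients. Here only the scalar
function $\phi$ may be changed.

Between steady no-slip walls, Couette flow is stable under initial perturbations of size $c\nu^{1/2}$
in $H^2$, by Chen, Li, Wei and Zhang \cite{CLWZ}. Theorem \ref{thmC} (i) is a short consequence of their
linear estimate. See \cite{BHILW,LSZ} for other shear flows and \cite{HNZ} for Robin conditions.
The instability results of Grenier \cite{Gre}, Grenier and Nguyen \cite{GN}, Bian and Grenier \cite{BG}
and \cite{BGMZ} concern times over which the layer is essentially frozen, and so do not meet the
difficulty above.

\section{The frozen profiles}

\subsection{Preliminaries}

Let $\cH=H^1_0(0,\infty)$, with the scalar product
$$
(\psi,\chi)=\int_0^\infty\psi'\bar\chi'+\alpha^2\psi\bar\chi
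$$
and the norm $\|\cdot\|$. Through $\psi\mapsto(\psi',-i\alpha\psi)$, it is a closed subspace of
$L^2(0,\infty)^2$. Let $A\ge\alpha^2$ be the self-adjoint operator on $\cH$ associated with the form
$\int\Delta_\alpha\psi\,\Delta_\alpha\bar\chi$ on $H^2_0$. Its domain is $H^3\cap H^2_0$, and
$\|\psi\|_{H^3}\le C\|A\psi\|$. Define $B(V)$ by
\beq\label{B}
(B(V)\psi,\chi)=-i\alpha\int_0^\infty(V\psi'-V'\psi)\bar\chi'+\alpha^2V\psi\bar\chi .
\eeq
Then \eqref{OS} reads
\beq\label{ev}
\partial_t\psi+A\psi=R\,B(w(t))\psi ,
\eeq
and we denote its propagator by $S(t,s)$. By Hardy's inequality,
\beq\label{Bb}
\|B(V)\|\le C\|V\|_{L^\infty}+C\|\min(Y,1)V'\|_{L^\infty}.
\eeq
For smooth real $V$, integration by parts gives
\beq\label{vort}
\begin{aligned}
\Delta_\alpha B(V)\psi&=-i\alpha(V\Delta_\alpha\psi-V''\psi),\\
\Delta_\alpha B(V)^*\chi&=i\alpha(V\Delta_\alpha\chi+2V'\chi').
\end{aligned}
\eeq
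We call \emph{profile} a smooth real function $V\in W^{1,\infty}$ such that $V'\to0$ at infinity.
In this case $B(V)$ is skew-adjoint up to a compact operator, and
\beq\label{Re}
\Re(B(V)\psi,\psi)=\Re\Bigl(i\alpha\int V'\psi\bar\psi'\Bigr)
\eeq
is weakly continuous on bounded sets. Off the imaginary axis, the spectrum of $B(V)$ thus consists of
isolated eigenvalues of finite multiplicity. Those with positive real part are the numbers $-i\alpha c$
of \eqref{Ray}. Hence $e^{B(V)}$ has spectral radius $e^{\gamma(V)}$, and $\gamma$ is continuous for the
$W^{1,\infty}$ norm.

Assume now that $\phi$ is analytic, so that $B(w(t))$ is holomorphic and bounded in a strip.
We have $\|e^{-zA}\|\le1$ for $\Re z\ge0$. Duhamel's series along the segment $[s,t]$ shows that $S(t,s)$
is holomorphic for $t,s$ in this strip with $\Re(t-s)>0$, and that
\beq\label{hol}
\|S(t,s)\|\le e^{CR|t-s|}.
\eeq
Moreover
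\beq\label{AS}
AS=-\partial_tS+RB(w(t))S,\qquad SA=\partial_sS+RSB(w(s)).
\eeq
Cauchy's estimates then give, for real times with $\frac1{2R}\le t-s\le\frac2R$,
\beq\label{smooth}
\|A\,\partial_t^lS(t,s)\|+\|A\,\partial_s^lS(t,s)^*\|\le C_lR^{l+1}.
\eeq

\subsection{Long waves: proof of Theorem \ref{thmS} (i)}

We use the classical long wave expansion of the Rayleigh equation, see \cite{DR}. By compactness it is
enough to show that $\gamma(V)>0$ for $V=w(t_n,\cdot)$, $\alpha=\alpha_n$ and $n$ large, whenever
$t_n\to t$ and $\alpha_n\to0$.

For large $Y$, the function $w(t,\cdot)-\hat\phi_0$ and its derivatives are governed by the lowest nonzero
harmonic in \eqref{w}, which is a damped sinusoid. Its distant critical points are therefore nondegenerate,
with distinct critical values, different from $\hat\phi_0$ and tending to $\hat\phi_0$. Since $w(t,\cdot)$
is entire, it has finitely many critical points in every bounded interval. We may thus choose a
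nondegenerate local maximum, with second derivative $-2\kappa<0$, whose level is neither $\hat\phi_0$, nor
$w(t,0)$, nor another critical level. This level is crossed transversally at finitely many other points.
The same is true for $V=w(t_n,\cdot)$. We call $Y_*$ the corresponding maximum point and put $V_*=V(Y_*)$.

Let $c=V_*+\alpha^{2/3}z$, with $z$ in a compact subset of the open upper half plane. Put $u=V-c$ and
$u_\infty=\hat\phi_0-c$. We solve the Riccati equation
$$
F'=u^{-2}-\alpha^2u^2F^2
$$
in the form $\alpha F=-u_\infty^{-2}+f$. This leads to
\beq\label{ric}
\begin{gathered}
f(Y)=-J(Y)-\alpha\int_Y^\infty u^2\,(2u_\infty^{-2}f-f^2),\\
J(Y)=\alpha\int_Y^\infty\bigl(u^{-2}-u^2u_\infty^{-4}\bigr).
\end{gathered}
\eeq
A transversal crossing contributes $O(\alpha^{-2/3})$ to $\int|u|^{-2}$. Near $Y_*$ we substitute
$Y=Y_*+\alpha^{1/3}x$ and use dominated convergence. We obtain $|J(Y)|\le Ce^{-Y/2}$ and
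$$
J(0)\longrightarrow\int_{\mathbb R}\frac{dx}{(z+\kappa x^2)^2}=\frac{\pi}{2\sqrt\kappa}\,z^{-3/2}.
$$
For small $\alpha$, \eqref{ric} is a contraction on a ball for the norm $\sup e^{Y/2}|f|$. Its solution is
holomorphic in $z$, and $f=-J+O(\alpha)$. Hence, locally uniformly in $z$,
$$
\alpha F(0)\longrightarrow-a-\frac{\pi}{2\sqrt\kappa}\,z^{-3/2},\qquad a=\lim\,(V_*-\hat\phi_0)^{-2}>0 .
$$
The limit has a zero with argument $2\pi/3$. By Hurwitz's theorem, $F(0)=0$ for some $c$ with $\Im c>0$.

Put $E=\exp\int_0^Y\alpha^2u^2F$ and $\psi=uFE$. Then $(FE)'=E/u^2$ and $E'=\alpha^2u^2FE$, so that
$u\Delta_\alpha\psi=u''\psi$. Moreover $\psi(0)=0$, $\psi'(0)\ne0$, and $\psi$ decays like $e^{-\alpha Y}$.
Thus $\psi$ solves \eqref{Ray}. \qed

\begin{corollary}\label{corClaim}
Let $\phi\neq0$ be a trigonometric polynomial of any period, with mean zero. Let $\tilde w$ solve the heat
equation on $Y>0$ with $\tilde w(t,0)=\phi(t)$ and $\tilde w(0,\cdot)=0$. For every small $\alpha>0$, we have
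$\gamma(\tilde w(t,\cdot))>0$ for all large $t$.
\end{corollary}

\begin{proof}
By scaling, the period is $2\pi$. The difference $\tilde w-w$ solves the Dirichlet heat equation with an
integrable datum, so it tends to $0$ in $W^{1,\infty}$. We conclude by \eqref{H} and the continuity of $\gamma$.
\end{proof}

The boundary value in the claim of \cite{BGMZ} is of this form, and adding a constant to a profile only
translates $c$. The claim is therefore true.

\subsection{Growth over short time intervals}

For operators $T_n$ and $T$, we will often use the following property:
\beq\label{star}
u_n\rightharpoonup u\ \Longrightarrow\
\left\{\begin{array}{l} T_nu_n\rightharpoonup Tu,\\[2pt]
\limsup\|T_nu_n-Tu\|\le\limsup\|u_n-u\| .\end{array}\right.
\eeq
By expanding the squares, the second line follows from the first and from
\beq\label{star2}
\limsup\bigl(\|T_nu_n\|^2-\|u_n\|^2\bigr)\le\|Tu\|^2-\|u\|^2 .
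\eeq

\begin{lemma}\label{lemlim}
Let $V$ be a profile, let $R_n\to\infty$, and let $V_n(s)$ be profiles which tend to $V$ in $W^{1,\infty}$,
uniformly for $0\le s\le L$. Let $T_n$ be the propagator from $0$ to $L$ of
$\partial_s\psi+R_n^{-1}A\psi=B(V_n(s))\psi$. Then \eqref{star} holds with $T=e^{LB(V)}$.
The same is true with $B^*$ in place of $B$.
\end{lemma}

\begin{proof}
The solutions $\psi_n$ with data $u_n$ are bounded in $\cH$. Testing against functions in
$C_c^\infty(0,\infty)$, we find that $\psi_n(s)\rightharpoonup\psi(s)=e^{sB(V)}u$ for every $s$. Next,
$$
\|\psi_n(L)\|^2-\|u_n\|^2\le2\int_0^L\Re(B(V_n)\psi_n,\psi_n)\,ds .
$$
By the weak continuity of \eqref{Re}, the right hand side tends to $\|\psi(L)\|^2-\|u\|^2$. This is
\eqref{star2}. The form \eqref{Re} is the same for $B^*$.
\end{proof}

\begin{lemma}\label{lemgrowth}
Let $\phi$ be smooth and let $\phi_R\to\phi$ in $C^2$ as $R\to\infty$. Let $S$ be the propagator associated
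with $\phi_R$ and $R$. Let $\eta>0$. For every large enough integer $n$, put
$$
\tau=2\pi/n,\qquad s_j=j\tau,\qquad\gamma_j=\gamma(w(s_j,\cdot)).
$$
Then, for $R$ large and $s_j-\tau\le s\le t\le s_{j+1}+\tau$,
\beq\label{up}
\|S(t,s)\|\le C_\eta e^{(\gamma_j+\eta)R(t-s)} .
\eeq
If \eqref{H} holds, we also have
\beq\label{low}
\|S(t,s)\|\ge C_\eta^{-1}e^{(\gamma_j-\eta)R(t-s)} .
\eeq
\end{lemma}

\begin{proof}
Fix $t_0$, and let $\cT_m$ be the set of the operators $S(t+1/R,t)$ with $R\ge m$ and $|t-t_0|\le1/m$.
By Lemma \ref{lemlim}, these sets satisfy the assumptions of Lemma \ref{lemA} of the Appendix, with
$T=e^{B(w(t_0))}$. This gives the two bounds near $t_0$, with rates $\gamma(w(t_0))\pm\eta/2$. We conclude
by the compactness of $\mathbb T$ and the continuity of $\gamma$.
\end{proof}

Multiplying the bounds \eqref{up} over one period, we obtain
\beq\label{upper}
\limsup_{R\to\infty}R^{-1}\log\rho(\phi_R,\alpha,R)\le\Gamma(\phi,\alpha).
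\eeq

\section{Proof of Theorem \ref{thmS} (ii)}

In view of \eqref{upper}, only the lower bound remains to be proved. Let $\phi$ be analytic and satisfy
\eqref{H}, and let $S$ be its propagator. We fix a small $\eta>0$ and then $n\ge3$ as in Lemma
\ref{lemgrowth}, so large that $\tau\sum_{j<n}\gamma_j\ge\Gamma-\eta$. We put
$$
h=\eta\tau R,\qquad\hbox{so that}\qquad nh=2\pi\eta R .
$$
The constants in expressions like $Ch$ or $C\eta\tau$ are independent of $\eta$, $n$ and $R$.
We write $R^{O(1)}$ for a power of $R$ whose exponent may depend on $\eta$. For large $R$ such a
factor is less than $e^h$.

\subsection{The response from the wall to the wall}

Let $\ell\psi=\psi''(0)$ be the vorticity at the wall. It is a bounded functional on the domain of $A$.
For $t>s$, let $S(t,s)\ell^*\in\cH$ be the vector defined by
$(S(t,s)\ell^*,\chi)=\overline{\ell S(t,s)^*\chi}$. As a function of $t$, it solves \eqref{ev}. We set
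$$
G(t,s)=\ell\,S(t,s)\,\ell^* .
$$
We first show that a growing solution is visible at the wall.

\begin{lemma}\label{lemobs}
Let $b>0$. For $R$ large, let $\psi$ be a solution of \eqref{ev} on $I=[t_*-R^{-1/2},t_*]$ such that
$$
\|\psi(t)\|\le e^{-bR(t_*-t)}\|\psi(t_*)\|\qquad\hbox{for }t\in I .
$$
Then $|\ell\psi(t)|\ge\|\psi(t_*)\|$ for some $t\in I$. The same holds, with time reversed, for the
adjoint equation.
\end{lemma}

\begin{proof}
If not, there is a sequence $R\to\infty$ along which $\|\psi(t_*)\|=1$ and $|\ell\psi|\le1$ on $I$. We may
assume that $w(t_*)$ converges to a profile $V$. Let $\omega=\Delta_\alpha\psi$ and
$t_1=t_*-R^{-1/2}+R^{-1}$. By \eqref{smooth},
$\|\omega(t_1)\|_{L^\infty}\le CRe^{-b\sqrt R}\le1$.

By \eqref{vort}, in both the direct and the adjoint case, $\omega$ solves a heat equation with a purely
imaginary potential and a source bounded by $CR(|\psi|+|\psi'|)$. Let $m$ be the supremum of $|\omega|$ for
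$t_1\le t\le t_*$. We use the maximum principle for $|\omega|$ and the inequality
$$
\|\psi'\|_{L^\infty}\le C\|\psi\|+C\|\psi\|^{2/3}\|\omega\|_{L^\infty}^{1/3}.
$$
They give $m\le C+Cm^{1/3}$. Hence $\psi(t)$ is bounded in $W^{2,\infty}$.

By Lemma \ref{lemlim}, along a subsequence, $\psi(t_*+s/R)$ converges weakly for each $s\le0$ to a solution
$\psi_\infty$ of $\partial_s\psi_\infty=B(V)\psi_\infty$, with $\|\psi_\infty(s)\|\le e^{bs}$. The bound in
$W^{2,\infty}$ implies $\psi_\infty'(s,0)=0$. Applying \eqref{star} on $[-L,0]$, we get
$\limsup\|\psi(t_*)-\psi_\infty(0)\|\le2e^{-bL}$ for every $L$. Thus $\|\psi_\infty(0)\|=1$.

Since $\psi_\infty$ decays like $e^{bs}$ as $s\to-\infty$, it takes its values in the finite dimensional
spectral subspace of $B(V)$ corresponding to $\Re\lambda>b/2$. These values span a nonzero invariant
subspace, which contains an eigenfunction. By \eqref{vort}, this eigenfunction solves a second order
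differential equation, which is regular because $\Re\lambda\ne0$. It vanishes at $0$ together with its
derivative, so it is zero. This is a contradiction. The same argument applies to $B(V)^*$.
\end{proof}

\begin{lemma}\label{lemG}
There is $C_0\geq1$ such that, for $\eta$ small and $R$ large, there exist times $t_0,\dots,t_n$ with
$|t_j-s_j|\le\tau/4$ and $t_n=t_0+2\pi$, for which
$$
G_j=G(t_{j+1},t_j),\qquad S_j=S(t_{j+1}-1/R,\,t_j+1/R)
$$
satisfy
$$
|G_j|\ge e^{\gamma_j\tau R-C_0h},\qquad\|S_j\|\le e^{\gamma_j\tau R+C_0h}\qquad(0\le j<n).
$$
\end{lemma}

\begin{proof}
\emph{Step 1: one good pair of times for each $j$.}
Let $\psi$ solve \eqref{ev} on $[a,s_{j+1}]$, where
$$
|a-s_j|\le C\eta\tau,\qquad\|\psi(a)\|\le e^h,\qquad\|\psi(s_{j+1})\|\ge e^{\gamma_j\tau R-Ch}.
$$
Let $t_*$ be a point where $e^{-\gamma_jRt/2}\|\psi(t)\|$ is maximal. By \eqref{up},
$$
e^{\gamma_jR(t_*-s_j)+C'h}\ge\|\psi(t_*)\|\ge e^{-\gamma_jR(s_{j+1}-t_*)/2}\,e^{\gamma_j\tau R-Ch}.
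$$
By \eqref{H}, $\gamma_j$ is bounded below, and so $s_{j+1}-t_*\le C''\eta\tau$. Lemma \ref{lemobs} now gives
a time $t$ such that, with a new constant,
$$
|t-s_{j+1}|\le C\eta\tau,\qquad|\ell\psi(t)|\ge e^{\gamma_j\tau R-Ch}.
$$
The same statement holds for the adjoint equation, with time reversed.

By \eqref{low}, there is a unit vector $\chi$ with $\|S(s_{j+1},s_j)^*\chi\|\ge e^{\gamma_j\tau R-2h}$. The
adjoint statement gives $s$ with $|s-s_j|\le C\eta\tau$ and
$|\ell S(s_{j+1},s)^*\chi|\ge e^{\gamma_j\tau R-Ch}$. Hence the solution $S(t,s)\ell^*$ has at least this norm
at time $s_{j+1}$. By \eqref{smooth}, its norm at time $a=s+1/R$ is at most $CR$. We apply the direct statement
to it. We conclude that, for some constant $C_2$ and $I_j=[s_j-C_2\eta\tau,s_j+C_2\eta\tau]$,
\beq\label{onept}
\max_{I_{j+1}\times I_j}|G|\ge e^{\gamma_j\tau R-Ch}.
\eeq

\emph{Step 2: most pairs are good.}
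Let $t,s$ be complex, within a distance $20C_2\eta\tau$ of $s_{j+1}$ and $s_j$ respectively. We write
$S(t,s)=S(t,t')S(t',s')S(s',s)$ with $t'=s_{j+1}-30C_2\eta\tau$ and $s'=s_j+30C_2\eta\tau$. By \eqref{hol} and
\eqref{up},
$$
\|S(t,s)\|\le e^{\gamma_j\tau R+Ch}.
$$
This gives the bound on $S_j$ for any choice of $t_j\in I_j$. By \eqref{AS} and Cauchy's estimates, $G$ is
holomorphic and satisfies the same type of bound on the polydisc of radius $15C_2\eta\tau$.

We recall Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Lev}. Let $f$ be holomorphic with
$|f|\le1$ in $|z|<15$, and let $\max_{[-1,1]}|f|\ge a$ for some $a\in(0,1/2]$. Then $|f|\ge a^C$ on $[-1,1]$
outside a set of measure $1/100$, where $C$ is an absolute constant. Applying this in each variable and using
\eqref{onept}, we get
\beq\label{good}
|G(t,s)|\ge e^{\gamma_j\tau R-C_0h}
\eeq
on $I_{j+1}\times I_j$, outside a set of relative measure $1/100$.

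\emph{Step 3: choice of the times.}
We identify $I_n$ with $I_0$. Call $t\in I_j$ typical if it forms a pair satisfying \eqref{good} with at least
$9/10$ of the points of $I_{j+1}$, and also with at least $9/10$ of the points of $I_{j-1}$. At least $8/10$ of
the points of $I_j$ are typical. We choose $t_0,\dots,t_{n-2}$ successively, each typical and paired with the
previous one. We then choose $t_{n-1}$ paired with both $t_{n-2}$ and $t_n=t_0+2\pi$.
\end{proof}

\subsection{The effect of a burst}

From now on
$$
\delta=e^{-20C_0h},\qquad Z=Y/\delta,\qquad\mu=e^{i\pi/4}.
$$
Note that $\delta$ is exponentially small in $R$. Fix a real $\theta\in C_c^\infty(-1,1)$ with $\int\theta^2=1$.
Let $g_j$ be the $2\pi$-periodic extension of
$$
\theta\Bigl(\frac{t-t_j}{\delta}\Bigr)\cos\Bigl(\frac{t-t_j}{\delta^2}\Bigr),
$$
and let $v_j$ be its Stokes layer. In this subsection we translate time so that $t_j=0$, and we drop the index $j$.

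By \eqref{w},
$$
v=\Re\sum_k\frac{\delta}{2\pi}\,\hat\theta(\xi_k)\,e^{ikt}\,e^{-\sqrt{i(1+\delta\xi_k)}\,Z},
\qquad\xi_k=\delta k-\delta^{-1}.
$$
We expand the last factor in powers of $\delta\xi$ up to an order $L\ge1$. The remainder and its derivative in $Z$
are $O(|\delta\xi|^L)$, uniformly in $\xi\in\mathbb R$ and $Z\ge0$. Since $\hat\theta$ decays rapidly, we get
\beq\label{tail}
\sup_t\|v-v^0\|_{W^{1,\infty}}\le C_L\delta^{L-1},
\eeq
where $v^0$ is the periodic extension of
\beq\label{v0}
\Re\sum_{l<L}\delta^l\,\theta^{(l)}(t/\delta)\,e^{it/\delta^2}\,p_l(Z)e^{-\mu Z}.
\eeq
The $p_l$ are polynomials, and $p_0=1$. By \eqref{Bb}, for large $R$, the norms $\|B(v)\|$ and $\|B(v^0)\|$ are
bounded by a constant independent of $L$.

\begin{lemma}\label{lemK}
Let $K$ be the coefficient of $\sigma^2$ in the propagator from $-1/R$ to $1/R$ of \eqref{ev}, with $w$ replaced by
$w+\sigma v^0$. There is an absolute constant $\kappa_0>0$ such that
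$$
K=-\kappa_0\alpha^2R^2\delta^6\,\bigl[\,S(1/R,0)\ell^*\,\ell S(0,-1/R)+E\,\bigr],
\qquad\|E\|\le R^{O(1)}\delta^{1/2}.
$$
\end{lemma}

\begin{proof}
In this proof, $O(\cdot)$ allows for factors $R^{O(1)}$. Let $\psi_0,\chi_0$ be unit vectors, and let
$\psi(t)=S(t,-1/R)\psi_0$ and $\chi(t)=S(1/R,t)^*\chi_0$. By \eqref{smooth}, these functions and their first two time
derivatives are $O(1)$ in $H^3$ for $|t|\le\delta$. Duhamel's formula gives
\beq\label{duh}
\begin{gathered}
(K\psi_0,\chi_0)=R^2\int_{-\delta}^\delta\bigl(\psi_1(t),B(v^0(t))^*\chi(t)\bigr)dt,\\
\psi_1(t)=\int_{-\delta}^tS(t,s)B(v^0(s))\psi(s)\,ds .
\end{gathered}
\eeq
A function $\zeta\in H^3\cap H^2_0$ satisfies
\beq\label{tay}
\zeta'=Y\ell\zeta+O(Y^{3/2}\|\zeta\|_{H^3}),\qquad\zeta=\tfrac12Y^2\ell\zeta+O(Y^{5/2}\|\zeta\|_{H^3}).
\eeq
By \eqref{B} and Hardy's inequality, if $V$ is a fixed Schwartz function of $Z$, then
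\beq\label{small}
\|B(V)\zeta\|+\|B(V)^*\zeta\|\le C\delta^{3/2}\|\zeta\|_{H^3}.
\eeq

\emph{Step 1: averaging in time.}
Let $Q_\pm=(A\pm i\delta^{-2})^{-1}$, so that $\|Q_\pm\|\le\delta^2$. For $f$ supported in $[-\delta,\delta]$, put
$$
D[f](t)=\int_{-\delta}^tS(t,s)e^{\pm is/\delta^2}f(s)\,ds .
$$
Applying $\partial_t+A-RB(w)$ to $e^{\pm it/\delta^2}Q_\pm f$, we see that
$$
D[f]=e^{\pm it/\delta^2}Q_\pm f-D[f_1],\qquad f_1=Q_\pm\partial_tf-RB(w)Q_\pm f .
$$
Suppose that $\partial_t^lf=O(\delta^{3/2-l})$ for $l\le2$. Then $\partial_t^lf_1=O(\delta^{5/2-l})$ for $l\le1$. Using
the identity a second time, we get $D[f_1]=O(\delta^{9/2})$ for $|t|\le\delta$.

We apply this to each term of \eqref{v0}. With $\mu_+=\mu$, $\mu_-=\bar\mu$ and $V_\pm=e^{-\mu_\pm Z}$, we obtain
$$
\psi_1(t)=\frac12\theta(t/\delta)\sum_\pm e^{\pm it/\delta^2}Q_\pm B(V_\pm)\psi(t)+O(\delta^{9/2}).
$$
We insert this in \eqref{duh}. The remainder and the terms $l\ge1$ of \eqref{v0} contribute $O(\delta^7)$, by
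\eqref{small}. So do the terms containing $e^{\pm2it/\delta^2}$, after one integration by parts. Replacing $\psi(t)$ and
$\chi(t)$ by their values at $t=0$ costs the same. Hence
\beq\label{avg}
(K\psi_0,\chi_0)=\frac{R^2\delta}4\sum_\pm\bigl(B(V_\mp)Q_\pm B(V_\pm)\psi(0),\chi(0)\bigr)+O(\delta^7).
\eeq

\emph{Step 2: computation in the layer.}
We treat the sign $+$. Let $a=\ell\psi(0)$ and $b=\ell\chi(0)$. By \eqref{B} and \eqref{tay}, for $\zeta\in\cH$,
\beq\label{src}
(B(V_+)\psi(0),\zeta)=-i\alpha a\delta\int\Bigl(Z+\frac\mu2Z^2\Bigr)e^{-\mu Z}\,\bar\zeta'\,dY+O(\delta^2\|\zeta\|).
\eeq
Let
$$
P(Z)=\frac{Z^3}{12}+\frac{3Z^2}{8\mu}+\frac{3Z}{8\mu^2},\qquad N=Pe^{-\mu Z},\qquad\Psi(Z)=\int_0^ZN .
$$
We have $2\mu P_Z-P_{ZZ}=Z+\mu Z^2/2$, that is $iN-N_{ZZ}=(Z+\mu Z^2/2)e^{-\mu Z}$. Let
$$
\psi^a=-i\alpha a\,\delta^4\,\Psi(Y/\delta)\,\vartheta(Y),
$$
where $\vartheta$ is a fixed cutoff function equal to $1$ near $0$. Then $\psi^a$ is in the domain of $A$. For
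$\zeta\in H^2_0$, the quantity $((A+i\delta^{-2})\psi^a,\zeta)$ equals
$$
\int\bigl(i\delta^{-2}\psi^{a\prime}-\psi^{a\prime\prime\prime}+2\alpha^2\psi^{a\prime}\bigr)\bar\zeta'
+\alpha^2(i\delta^{-2}+\alpha^2)\psi^a\bar\zeta ,
$$
which coincides with \eqref{src} up to $O(\delta^2\|\zeta\|)$. Therefore $Q_+B(V_+)\psi(0)=\psi^a+O(\delta^4)$ in $\cH$.
Using \eqref{small}, \eqref{B} and \eqref{tay},
$$
\bigl(B(V_-)Q_+B(V_+)\psi(0),\chi(0)\bigr)=-\alpha^2\delta^5\,I\,a\bar b+O(\delta^{11/2}),
$$
where, by an integration by parts,
$$
I=\int_0^\infty(N+\bar\mu\Psi)Ze^{-\bar\mu Z}\,dZ=\int_0^\infty(2Z+\mu)P(Z)e^{-\sqrt2Z}\,dZ .
$$
The sign $-$ gives the same expression with $\bar I$. Finally
$$
\Re\bigl[(2Z+\mu)P\bigr]=\frac{Z^4}6+\frac{5Z^3}{6\sqrt2}+\frac{3Z^2}8+\frac{3Z}{8\sqrt2}
$$
is positive. The lemma follows from \eqref{avg}, with $\kappa_0=\frac12\Re I$.
\end{proof}

\subsection{From the trace to the multipliers}

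For $\sigma=(\sigma_0,\dots,\sigma_{n-1})$, let $\cP(\sigma)$ be the period map, starting at time $t_0-1/R$, associated
with the wall velocity
$$
\phi_\sigma=\phi+\sum_j\sigma_jg_j .
$$
Let $\cP^0(\sigma)$ be the same map with each $v_j$ replaced by $v_j^0$. Both are entire in $\sigma$. They are bounded by
$e^{C_3R}$ for complex $|\sigma_j|\le1$, where $C_3$ may depend on $n$ but not on $L$. Since $\delta$ is exponentially
small, \eqref{tail} allows us to fix $L$, independent of $R$, such that
\beq\label{PP0}
\|\cP(\sigma)-\cP^0(\sigma)\|\le1\qquad\hbox{for }|\sigma_j|\le1 .
\eeq

\emph{Step 1: a Taylor coefficient which is almost of rank one.}
The functions $v_j^0$ have disjoint supports in time. Hence the coefficient of $\sigma_0^2\cdots\sigma_{n-1}^2$ in $\cP^0$ is
$$
\cP_*=S_{n-1}K_{n-1}\cdots S_0K_0 ,
$$
where $K_j$ is given by Lemma \ref{lemK} at time $t_j$. Thus
$K_j=-\kappa_0\alpha^2R^2\delta^6(b_j\ell_j+E_j)$, where the vector $b_j$ and the functional $\ell_j$ have norms
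at most $CR$, and
$$
\ell_{j+1}S_jb_j=G_j,\qquad\ell_n=\ell_0 .
$$
We expand the product. The term without any $E_j$ is an operator $T_*$ of rank one, with trace $\prod_jG_j$. Consider a term
containing $m\ge1$ factors $E_j$. All but at most $2m+1$ of the operators $S_j$ stand between $\ell_{j+1}$ and $b_j$, and
produce the scalar $G_j$. For the others we use $\|S_j\|\le e^{2C_0h}|G_j|$. The norm of this term is therefore at most
$$
R^{O(1)}e^{-10mC_0h}\,e^{2(2m+1)C_0h}\prod_j|G_j| .
$$
It follows that
\beq\label{rank1}
\cP_*=(-\kappa_0\alpha^2R^2\delta^6)^n\,(T_*+E_*),\qquad\|E_*\|\le e^{-h}\prod_j|G_j| .
\eeq

\emph{Step 2: interpolation.}
Let $r=\delta^{2k+1}$. If $\sigma\in[-r,r]^n$, then $\|\phi_\sigma-\phi\|_{C^k}\le C\delta$. Choose an integer $d\ge2$,
independent of $R$, such that $r^de^{C_3R}\le1$. For $|\sigma_j|\le r$, the map $\cP^0$ differs by $O(1)$ from its Taylor
polynomial of degree $d$ in each variable. We use Lagrange interpolation on a fixed grid of $[-1,1]^n$, together with
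\eqref{PP0}. This gives finitely many points $\sigma^p\in[-r,r]^n$ and numbers $a_p$ such that
\beq\label{lag}
r^{2n}\cP_*=\sum_pa_p\,\cP(\sigma^p)+O(1).
\eeq
The numbers $a_p$, and the number of points, do not depend on $R$.

\emph{Step 3: reduction to dimension $O(R^2)$.}
Let $V$ be the Stokes layer of $\phi_{\sigma^p}$ at some time. Then $\|V'\|_{L^2}\le C$, since $k\ge2$. An orthonormal
family $e_1,\dots,e_m$ in $\cH$ satisfies $\sum_l|e_l(Y)|^2\le1/(2\alpha)$, by Bessel's inequality. By \eqref{Re} and the
Cauchy-Schwarz inequality,
$$
\sum_{l\le m}\Re(B(V)e_l,e_l)\le C\sqrt m .
$$
We now use Liouville's formula for $m$-dimensional volumes, as in \cite[Chapter V]{Tem}. Since $A\ge0$, the product of the
first $m$ approximation numbers of $\cP(\sigma^p)$ is at most $e^{CR\sqrt m}$. For $m\ge C^2R^2$, the $m$-th one is
therefore at most $e$. Thus $\cP(\sigma^p)$ is within distance $3$ of an operator $F_p$ of rank $O(R^2)$.

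Let $\Pi$ be the orthogonal projection on the sum of the ranges of $T_*$, $T_*^*$ and all the $F_p$, $F_p^*$. Its rank is
$O(R^2)$, and $\|\cP(\sigma^p)-\Pi\cP(\sigma^p)\Pi\|\le6$. By Lemma \ref{lemB} of the Appendix,
$$
|\tr\Pi\cP(\sigma^p)\Pi|\le R^{O(1)}\bigl(\rho(\phi_{\sigma^p},\alpha,R)+7\bigr).
$$
On the other hand, by \eqref{rank1}, $|\tr\Pi(T_*+E_*)\Pi|\ge\frac12\prod_j|G_j|$. Taking traces in \eqref{lag} and using
Lemma \ref{lemG}, we get
$$
R^{O(1)}\max_p\bigl(\rho(\phi_{\sigma^p},\alpha,R)+7\bigr)\ge(r^2\delta^6)^n\,e^{R\tau\sum_j\gamma_j-C_0nh}
\ge e^{R(\Gamma-C_k\eta)} .
$$
Here $C_k$ does not depend on $\eta$, because $r$ and $\delta$ are fixed powers of $e^{-h}$ and $nh=2\pi\eta R$.
We take for $\phi_R$ the function $\phi_{\sigma^p}$ which realizes the maximum. As $\eta$ is arbitrarily small and
$\Gamma>0$, Theorem \ref{thmS} is proved. \qed

\subsection{Proof of Corollary \ref{corG}}

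We first note that the period map $T$ of \eqref{ev} is a contraction plus a compact operator. Indeed, if
$u_n\rightharpoonup0$, the energy inequality and the weak continuity of \eqref{Re} give
$\limsup\|Tu_n\|\le\limsup\|u_n\|$. The spectrum of $T$ outside the closed unit disc therefore consists of isolated
eigenvalues of finite multiplicity. Since $T$ depends continuously in norm on $\phi\in C^2$, so does $\rho$ at the points
where $\rho>1$.

For rational $\alpha>0$, let $\mathcal U_\alpha\subset C^\infty(\mathbb T)$ be the open set where \eqref{H} holds.
By Theorem \ref{thmS} (i), the union of the $\mathcal U_\alpha$ is dense. For $m\ge1$, consider the functions
$\phi\in\mathcal U_\alpha$ such that
$$
\log\rho(\phi,\alpha,R)>R\max\bigl(\Gamma(\phi,\alpha)-1/m,\,0\bigr)\quad\hbox{for some }R>m .
$$
They form an open set. It is dense in $\mathcal U_\alpha$, by Theorem \ref{thmS} (ii) and the density of analytic
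functions. We remove from $\bigcup_\alpha\mathcal U_\alpha$ the complements of these sets in $\mathcal U_\alpha$, which are
countably many nowhere dense sets. On the remaining residual set we conclude by \eqref{upper}. \qed

\section{Proof of Theorem \ref{thmC}}

\subsection{Linear instability}\label{seclin}

Theorem \ref{thmS} provides $\phi$, $\alpha$ and $R$ with $\rho>1$. By continuity, we may assume that $\phi$ is a
trigonometric polynomial. Subtracting its mean multiplies the period map by a number of modulus one. We let
$\Phi=R(\phi-\hat\phi_0)$. We denote by $w$ the Stokes layer of $\Phi$, and by $T$ its period map at Reynolds number $1$.

We work in the frame moving with velocity $-1$, and take $\nu/\eps$, $\nu/\eps^2$ and $\eps$ as units of length, time and
velocity. The viscosity becomes $1$, and the channel becomes $0<Y<H=2\eps/\nu$. The flow $U_g$ becomes
$$
U=qY+\sum_k\hat\Phi_ke^{ikt}\,\frac{\sinh(\sqrt{ik}\,(H-Y))}{\sinh(\sqrt{ik}\,H)},\qquad q=\frac{\nu}{\eps^2},
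$$
and the admissible wave numbers are the multiples of $2/H$. For $\nu\le1$ we have $q\le C_1^{-2}$ and $H\ge2C_1$.

Consider any sequences $q_n\to0$, $H_n\to\infty$ and $\alpha_n\to\alpha$. Let $\cH_n\subset L^2(0,\infty)^2$ be the space
of velocities $(\psi',-i\alpha_n\psi)$ with $\psi\in H^1_0(0,H_n)$, extended by zero. Let $T_n$ be the period map of the
linearized equations on $\cH_n$. We claim that \eqref{star} holds.

Let $u^n(t)$ be solutions whose data converge weakly. They satisfy
\beq\label{en}
\|u^n(2\pi)\|^2+2\iint\bigl(|\partial_Yu^n|^2+\alpha_n^2|u^n|^2\bigr)
=\|u^n(0)\|^2-2\Re\iint U_n'\,u^n_2\,\bar u^n_1 .
\eeq
They are thus bounded in $L^\infty L^2\cap L^2H^1_0$. We test the equation against fields with stream functions in
$C_c^\infty(0,\infty)$, and use that $U_n\to w$ locally. It follows that $u^n(t)$ converges weakly, for each $t$, to the
solution on the half line. The component $u_2^n(t)$ is bounded in $H^1$, so it converges locally uniformly. Moreover
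$U_n'-w'\to0$ uniformly on $(0,H_n)$, and $w'$ decays at infinity. Hence the last term of \eqref{en} converges. The
dissipation is weakly lower semicontinuous. Comparing with the energy identity of the limit, we get \eqref{star2}, and the
claim follows.

Fix $\rho_1$ with $1<\rho_1<\rho$. By Lemma \ref{lemA}, $T_n$ has spectral radius at least $\rho_1$ for large $n$. Since the
sequences were arbitrary, there is $d>0$ such that this holds whenever $q\le d$, $H\ge1/d$, and the wave number is within
$d$ of $\alpha$. In a bounded channel the period map is compact, so its spectral radius is the modulus of a multiplier.
Taking $C_1$ large and returning to the original units, we obtain the linear part of (ii).

\subsection{Nonlinear instability}\label{secnl}

We keep the rescaled variables. Then $|U'|\le K_0$, and there is a Floquet solution with growth rate at least
$\lambda_0=(\log\rho_1)/2\pi$. The constants $K_0$ and $\lambda_0$ do not depend on $\nu$ or $\eps$. Let $u_0$ be the real
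part of the initial value of this solution. The following argument, which trades one derivative for many in the amplitude
of the datum, is inspired by Yomdin's estimates \cite{Yom}.

Fix $\beta>0$. For $a\in\mathbb T$, let $(U,0)+F(a)$ be the Navier-Stokes solution with $F(a)|_{t=0}=\beta\sin a\,u_0$.
Suppose that $|F|\le c$ for all $a$ and at all times and points. We differentiate the equation $m$ times in $a$, multiply by
$\partial_a^mF$, and integrate in space and in $a$. At each point of space we use Moser's inequality
$$
\|\partial_a^m(F\otimes F)\|_{L^2_a}\le C_m\|F\|_{L^\infty_a}\|\partial_a^mF\|_{L^2_a}.
$$
Absorbing $\nabla\partial_a^mF$ in the dissipation, we get
$$
\frac d{dt}\|\partial_a^mF\|_{L^2}^2\le(K_0+C_m^2c^2)\,\|\partial_a^mF\|_{L^2}^2 .
$$
We choose an integer $m>2+(K_0+1)/\lambda_0$, and then $c=1/C_m$. Since the domain is bounded, $\|F\|_{L^2}$ is bounded in time.
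By interpolation in $a$,
$$
\|\partial_aF(0)\|_{L^2}\le C\|F\|_{H^2_aL^2}\le C\|F\|_{L^2}^{1-2/m}\|F\|_{H^m_aL^2}^{2/m}\le C'e^{(K_0+1)t/m},
$$
where $C$ and $C'$ do not depend on $t$. But $F(0)=0$, so $\partial_aF(0)$ solves the linearized equations with datum $\beta u_0$.
It grows at least like $e^{\lambda_0t}$, which is a contradiction.

Hence, for every $\beta$, one of the solutions $F(a)$ exceeds $c$ in $L^\infty$. The constant $c$ depends only on $K_0$ and
$\lambda_0$. This ends the proof of (ii).

\subsection{Stability below the threshold}

We use the following consequence of the space-time estimate of Chen, Li, Wei and Zhang \cite[Section 6]{CLWZ}.
Let $\nu\le\nu_0$ and $1\le|k|\le\nu^{-1/2}$. Let $\omega=(\partial_y^2-k^2)\psi$ solve
$$
\partial_t\omega+iky\,\omega-\nu(\partial_y^2-k^2)\omega=-ikf_1-\partial_yf_2,\qquad
\psi=\partial_y\psi=0\ \hbox{ at }y=\pm1 .
$$
Then, on any time interval starting at $0$, the velocity $u=(\partial_y\psi,-ik\psi)$ satisfies
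\beq\label{CLWZ}
k^2\|u\|_{L^2L^2}^2\le C\|\omega(0)\|_{H^1}^2+C\nu^{-1}\|(f_1,f_2)\|_{L^2L^2}^2 .
\eeq

The equations linearized at $U_g$ have this form, with
$$
f_1=-k^2W\psi,\qquad f_2=ik\,(W\partial_y\psi-\psi\,\partial_yW).
$$
The maximum principle and the interior estimates for the heat equation give
$|W|+(1-|y|)|\partial_yW|\le C\|g\|_{L^\infty}$. By Hardy's inequality,
$$
\|(f_1,f_2)\|_{L^2}\le Cc_0\nu^{1/2}|k|\,\|u\|_{L^2}.
$$
For small $c_0$, the last term of \eqref{CLWZ} is absorbed by the left hand side. Every Floquet solution with
$1\le|k|\le\nu^{-1/2}$ is thus square integrable on $t>0$, and its multiplier lies in the open unit disc.

For $|k|>\nu^{-1/2}$, the energy identity and Hardy's inequality give
$$
\frac12\frac d{dt}\|u\|_{L^2}^2\le\Bigl(\frac12+Cc_0\nu^{1/2}|k|-\nu k^2\Bigr)\|u\|_{L^2}^2\le-\frac14\|u\|_{L^2}^2 .
$$
The mode $k=0$ solves the Dirichlet heat equation. This proves (i). \qed

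\section{Pulsating flow in a pipe}

Consider the pipe $\{r<1,\ z\in\mathbb T\}$ with a fixed no-slip wall. We drive the fluid by the uniform pressure gradient
$-\partial_zp=4\nu-g'(t)$, with no body force. Let $W(t,r)$ be the periodic radial solution of $\partial_tW=\nu\Delta W$ in the
unit disc with $W(t,1)=g(t)$. Then
$$
U_g=\bigl(1-r^2+W(t,r)-g(t)\bigr)e_z
$$
is a solution. For $g=0$ it is the Hagen-Poiseuille flow, which is linearly stable at high Reynolds number \cite{CWZ}.

\begin{theorem}\label{thmP}
Theorem \ref{thmC} (ii) holds for this flow, with the same $\Phi$, possibly different constants, and axisymmetric perturbations.
\end{theorem}

\begin{proof}
We pass to the frame in which the wall moves with velocity $g$. This change of frame is periodic in time, since $g$ has mean zero.
We rescale as in Section \ref{seclin}, with $H=\eps/\nu$ and $r=1-Y/H$. The basic flow becomes
$$
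U=q\Bigl(2Y-\frac{Y^2}H\Bigr)+\sum_k\hat\Phi_ke^{ikt}\,\frac{I_0(\sqrt{ik}\,(H-Y))}{I_0(\sqrt{ik}\,H)},
$$
where $I_0$ is the modified Bessel function. By its asymptotic expansion, as $q\to0$ and $H\to\infty$, we again have $U\to w$
locally and $U'-w'\to0$ uniformly on $(0,H)$.

We identify an axisymmetric field without swirl with $\sqrt r\,(u_z,-u_r)\in L^2(0,\infty)^2$, extended by zero. This is an
isometry for the kinetic energy. The identity \eqref{en} holds with the weight $r$ and with an additional nonnegative term in the
dissipation. On compact sets of $Y$, we have $r\to1$ and the curvature terms of the equations tend to $0$. The proof of
\eqref{star} is therefore unchanged, and Lemma \ref{lemA} gives the linear instability. The argument of Section \ref{secnl} applies
as it stands, because bounded Navier-Stokes solutions remain smooth.
\end{proof}

\section{Appendix}

We prove here the two lemmas on operators which were used above. The first one is a cone argument.

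\begin{lemma}\label{lemA}
Let $\cH$ and $\cH_n$ be closed subspaces of a Hilbert space. Assume that every $u\in\cH$ is a strong limit of vectors
$u_n\in\cH_n$, and that the weak limit points of bounded sequences $u_n\in\cH_n$ lie in $\cH$. Let $T$ be a bounded operator on
$\cH$ with spectral radius $\rho\ge1$, whose spectrum outside the closed unit disc consists of isolated eigenvalues of finite
multiplicity. Let $\cT_n$ be uniformly bounded sets of operators on $\cH_n$. Assume that \eqref{star} holds along every
subsequence, for every choice of $T_n\in\cT_n$.

Let $\rho_+>\rho$. For large $n$, every product of $m$ elements of $\cT_n$ has norm at most $C\rho_+^m$. If $1<\rho_-<\rho$, this
norm is also at least $C^{-1}\rho_-^m$. The constant $C$ does not depend on $m$.
\end{lemma}

\begin{proof}
Property \eqref{star} is preserved by composition. For fixed $p$, it thus holds for any products $Q_n$ of $p$ elements of $\cT_n$,
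with limit $T^p$. Hence $\limsup\|Q_n\|\le\|T^p\|+2$, which is less than $\rho_+^p$ if $p$ is large. This gives the upper bound.

For the lower bound we may increase $\rho_-$, and assume that it is not the modulus of an eigenvalue. Let $\Pi$ be the spectral
projection of $T$ for $|z|>\rho_-$, composed with the orthogonal projection on $\cH$. It has finite rank. Choose $p$ such that
$\|T^pv\|\ge4\rho_-^p\|v\|$ on the range of $\Pi$, and $\|T^pv\|\le\rho_-^p\|v\|$ on $\cH\cap\ker\Pi$. The cone
$$
\mathcal C_n=\{u\in\cH_n:\ \|u-\Pi u\|\le\|\Pi u\|\}
$$
contains nonzero vectors for large $n$.

Let $u_n\in\mathcal C_n$ with $\|\Pi u_n\|=1$, and assume that $u_n\rightharpoonup u$. Then $\|\Pi u\|=1$, $\|u-\Pi u\|\le1$ and
$\limsup\|u_n-u\|\le2$. By \eqref{star}, $\Pi Q_nu_n\to T^p\Pi u$, whose norm is at least $4\rho_-^p$, and
$$
\limsup\|Q_nu_n-\Pi Q_nu_n\|\le\|T^p(u-\Pi u)\|+2\le3\rho_-^p .
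$$
Therefore, for large $n$, every product of $p$ elements of $\cT_n$ maps $\mathcal C_n$ into itself and multiplies $\|\Pi u\|$ by
at least $\rho_-^p$. This gives the lower bound when $p$ divides $m$. In the general case we add fewer than $p$ factors.
\end{proof}

\begin{lemma}\label{lemB}
Let $T$ be a bounded operator on a Hilbert space, with spectral radius $\rho$. Let $\Pi$ be an orthogonal projection of rank $m$
such that $\|T-\Pi T\Pi\|\le6$. Then
$$
|\tr\Pi T\Pi|\le2m\,(\rho+7)\log(1+\|T\|).
$$
\end{lemma}

\begin{proof}
Let $F=\Pi T\Pi$ and $N=T-F$. For $|z|>\rho+7$, we have $\|(z-N)^{-1}\|\le1$ and
$z-T=(1-F(z-N)^{-1})(z-N)$. Hence the function
$$
D(z)=\det\bigl(1-F(z-N)^{-1}\bigr)
$$
is holomorphic and has no zero in this region, including infinity. It satisfies $\log|D|\le m\log(1+\|T\|)$, and
$\log D(z)=-z^{-1}\tr F+O(z^{-2})$. We apply Carath\'eodory's inequality to $\log D$, in the variable $(\rho+7)/z$.
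\end{proof}

\end{document}
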